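\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{MainThm}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{PrimeThm}{Theorem \ref{Thm: Prime}}
\newtheorem*{CablingThm}{Theorem \ref{Thm: Cabling}}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\boundary}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ob}[1]{\overline{#1}}
\newcommand{\inter}[1]{\mathring{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Boring the Unknot}
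\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-trivial knot has transient number one if it can be unknotted by a homotopy which stays in a neighborhood of the knot and one attached arc. Knots of unknotting number one and knots of tunnel number one are examples. It is shown that knots of transient number one are prime, as conjectured by Eudave-Mu\~noz and Segura-Aguilar, and that they satisfy the cabling conjecture. In particular, the trefoils are the only knots of unknotting number one with a reducible surgery. The proofs view the exteriors of the knot and of the unknot as two 2--handle additions to one manifold, and combine Taylor's sutured manifold inequality with a count of waves in an infinite cyclic cover.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Transient Knots and Boring}
Let $K \subset S^3$ be a knot. Attach $n$ disjoint arcs to $K$ and let $W$ be a regular neighborhood of the resulting graph. The knot is \defn{transient} in $W$ if it is homotopic in $W$ to a knot which is trivial in $S^3$. The \defn{transient number} $\tr(K)$, introduced by Koda and Ozawa \cite{KO}, is the least $n$ for which the arcs can be chosen to make $K$ transient. It is a lower bound for both the unknotting number and the tunnel number. Koda and Ozawa found knots with $\tr(K) = 1$ for which both of those invariants exceed one.

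Norwood \cite{N} proved that tunnel number one knots are prime, and Scharlemann \cite{S1} proved the same for unknotting number one knots. Eudave-Mu\~noz and Segura-Aguilar \cite[Section 4]{EMS} proposed a common generalization.

\begin{conjecture}
A knot with transient number one is prime.
\end{conjecture}

They bounded $\tr(K)$ from below using the homology of cyclic branched covers. For instance, if $\tr(K) = 1$ then the double branched cover has cyclic first homology. This settles the conjecture for sums of knots whose determinants have a common factor, but such bounds say nothing when the Alexander polynomial is trivial. In another direction, McCoy and Zentner \cite{MZ} extended Scharlemann's theorem to knots which are unknotted by one proper rational tangle replacement. These too have transient number one. Their proof, like Zhang's proof \cite{Z} of Scharlemann's theorem, turns the move into a Dehn surgery on the double branched cover, and so needs the move to take place in a ball meeting the knot in two arcs. A homotopy in $W$ need not be of that kind.

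This paper proves the conjecture.

\begin{PrimeThm}
Knots with transient number one are prime.
\end{PrimeThm}

The same method applies to the cabling conjecture of Gonz\'alez-Acu\~na and Short \cite{GS}. This asserts that a surgery on a non-trivial knot is reducible only if the knot is a cable knot or torus knot and the slope is that of the cabling annulus. Among the known cases are satellite knots \cite{S3}, strongly invertible knots \cite{EM}, and band sums \cite{T3}. To our knowledge, the next theorem is new even for knots with unknotting number one.

\begin{CablingThm}
Knots with transient number one satisfy the cabling conjecture. The trefoils are the only knots with unknotting number one which have a reducible surgery.
\end{CablingThm}

A third consequence (Corollary \ref{Cor: Satellites}) is that a fibered satellite knot has transient number one exactly when it has tunnel number one.

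The approach is the one Taylor introduced in \cite{T1}. Let $W \subset S^3$ be a genus two handlebody with exterior $N$. A non-separating essential disc $\alpha \subset W$ determines a knot $L_\alpha$, the core of the solid torus $W - \inter{\eta}(\alpha)$. The exterior of $L_\alpha$ is the result of attaching a 2--handle to $N$ along $\boundary \alpha$. When two such discs $\alpha$ and $\beta$ intersect essentially, Taylor says that $L_\alpha$ is obtained by \defn{boring} $L_\beta$. His idea is to make $\boundary \beta$ a suture and to use a surface from the exterior of $L_\alpha$ as a parameterizing surface. If attaching the 2--handle along $\boundary \beta$ degenerates $N$, the outcome is an inequality. It bounds the complexity of the surface from below by the number of times its boundary leaves $\boundary \beta$ and returns on the same side. We call such a return a wave.

If $K$ is transient in $W$ and $N$ is boundary-irreducible, then $K$ is obtained by boring an unknot $L_\beta$ which is homotopic to $K$ in $W$. This was observed in \cite{EMS}. The main new ingredient here is Proposition \ref{Prop: Four Waves}: the homotopy forces the boundary of every essential disc in $W - K$ to have at least four waves. With two waves the inequality would be empty. With four it rules out disc intersections between $W$ and an essential torus. The inequality does not rule out annuli, and these are dealt with by moving $L_\beta$ off the torus.

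We quote the sutured manifold theorem in the refined form of \cite{T2, T3}. It descends from work of Gabai \cite{G}, Scharlemann \cite{S2}, and Lackenby \cite{L}, and Taylor has already used it to reprove that unknotting number one knots are prime \cite{T3}. When $N$ is boundary-reducible the argument is different, and uses Norwood's theorem and the results of \cite{EM, S3}.

\subsection{Notation}
Everything is piecewise linear, and manifolds and surfaces are compact and orientable unless they arise in an infinite cover. We write $\eta(A)$ for a closed regular neighborhood of $A$, $\inter{\eta}(A)$ for an open one, and $|A|$ for the number of components of $A$. A dot denotes algebraic intersection number. Homotopies of knots are free homotopies, with orientations chosen as convenient.

Throughout, $W \subset S^3$ is a genus two handlebody and $N = S^3 - \inter{W}$. Since $W$ is connected, $N$ is irreducible. The letters $\alpha$ and $\beta$ denote non-separating essential discs in $W$, with boundaries $a$ and $b$. The manifold obtained by attaching a 2--handle to $N$ along $b$ is $N[b]$, and $\ob{\beta}$ is the cocore of the 2--handle.

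A sphere is \defn{essential} if it does not bound a ball. A torus is \defn{essential} if it is incompressible and not boundary-parallel. An essential torus in the exterior of a knot $K$ bounds a knotted solid torus containing $K$, and its \defn{winding number} is the winding number of $K$ in that solid torus. We use repeatedly the following consequence of Schubert's genus inequality \cite{Sch}: a trivial knot in a knotted solid torus has winding number zero.

\section{Sutured Manifold Theory}

\subsection{Definitions}
We need only a little of the theory in \cite{S2}. A \defn{sutured manifold} structure on $N$ is a collection $\gamma$ of disjoint curves dividing $\boundary N$ into surfaces $R_+$ and $R_-$, with each curve adjacent to both. The surface $R_+$ is given the outward normal orientation and $R_-$ the inward one. The \defn{Thurston norm} of a surface is the sum of $\max\{0,-\chi\}$ over its components. A surface $S$ is \defn{taut} if it is incompressible and has least norm among surfaces with the same boundary representing $[S] \in H_2(N,\boundary S)$. The pair $(N,\gamma)$ is \defn{taut} if $N$ is irreducible and $R_+$ and $R_-$ are taut.

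\begin{definition}
Let $Q \subset N$ be a properly embedded surface transverse to $b$. A \defn{$b$--boundary compressing disc} for $Q$ is a disc whose interior misses $Q \cup \boundary N$ and whose boundary consists of an arc in $Q$ and a subarc of $b$.
\end{definition}

The next theorem is the main result of \cite{T2}, in the genus two form given in \cite[Theorem 2.1]{T3}. We omit a part of conclusion (3) which we do not use.

\begin{theorem}[Taylor]\label{Thm: Taylor}
Let $(N,\gamma)$ be taut, where $\gamma$ consists of three non-separating curves, one of which is $b$. Let $Q \subset N$ be a properly embedded surface which meets $b$, whose boundary meets $\gamma$ minimally, and which has no component that is a sphere or a disc disjoint from $\gamma$. Then one of the following holds:
\begin{enumerate}
\item There is a compressing disc or a $b$--boundary compressing disc for $Q$.
\item $N[b]$ has a lens space connected summand.
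\item $(N[b],\gamma - b)$ is taut. For each non-zero $y \in H_2(N[b],\boundary N[b])$ it has a taut sutured manifold hierarchy whose first surface represents $\pm y$, and $\ob{\beta}$ can be properly isotoped off that surface.
\item $-2\chi(Q) + |\boundary Q \cap \gamma| \geq 2|\boundary Q \cap b|$.
\end{enumerate}
\end{theorem}

All we need to know about the hierarchy is that its first surface is taut, and hence incompressible. Compare the remark following \cite[Theorem 2.1]{T3}.

\subsection{The Case of a Crossing Change}
Suppose that a crossing change turns $L_\alpha$ into the unknot $L_\beta$. Then $a$ meets $b$ four times, and the other two sutures can be chosen to miss $a$. Let $Q$ be the intersection of $N$ with a surface in the exterior of $L_\alpha$. Each puncture parallel to $a$ adds six to the left side of (4) and eight to the right side. So if (4) holds, a torus or an annulus has no such punctures. This is the model for what follows.

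Section \ref{Sutures} restates (4) in terms of waves, and Section \ref{Constructing Q} supplies surfaces for which (1) fails. Section \ref{Counting} finds a substitute for the four intersections of $a$ with $b$. These ingredients are combined in Section \ref{Boring}, and Section \ref{Transient} contains the applications.

\section{Placing Sutures}\label{Sutures}
Cut $\boundary W$ along $b$ and cap off the two boundary circles with discs $D_+$ and $D_-$. The result is a torus $T_b$, which we identify with $\boundary N[b]$ and with the boundary of $W - \inter{\eta}(\beta)$. Let $\zeta \subset \boundary W$ be a union of disjoint essential simple closed curves meeting $b$ minimally. Cutting along $b$ turns $\zeta$ into $|\zeta \cap b|$ arcs and possibly some circles.

\begin{definition}
A \defn{wave} of $\zeta$ is one of these arcs having both ends on $D_+$ or both ends on $D_-$. Its \defn{closure} is the simple closed curve in $T_b$ obtained by joining its ends across that disc. The number of waves is denoted $\mc{M}_b(\zeta)$.
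\end{definition}

For the boundary of a disc in $W$, waves are the ``meridional arcs'' of \cite{T1}. If $c$ is a single curve, $\mc{M}_b(c)$ is the number of times the sign of intersection with $b$ changes as one travels around $c$. In particular,
\begin{equation}\label{Eq: Signs}
\text{if } c \cdot b = 0 \text{ and } c \cap b \neq \varnothing, \text{ then } \mc{M}_b(c) \geq 2.
\end{equation}

The choice of sutures in the next lemma is Taylor's \cite{T1, T3}.

\begin{lemma}\label{Lem: Waves}
Suppose that $\mc{M}_b(\zeta) > 0$.
\begin{enumerate}
\item The closures of the waves of $\zeta$, and the components of $\zeta$ disjoint from $b$, are all essential in $T_b$ and have the same slope.
\item There is a pair of curves $\hat{\gamma} \subset \boundary W - b$ such that $\gamma = b \cup \hat{\gamma}$ consists of three non-separating curves dividing $\boundary W$ into two pairs of pants, $\zeta$ meets $\gamma$ minimally, and
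\[
|\zeta \cap \hat{\gamma}| = |\zeta \cap b| - \mc{M}_b(\zeta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The discs $D_+$ and $D_-$ meet equally many ends of arcs, so they carry equally many waves. Suppose that a wave at $D_+$, say, has inessential closure. Then it cobounds a disc with an arc of $\boundary D_+$. There are no bigons between $\zeta$ and $b$, so this disc contains $D_-$. It then contains a wave at $D_-$, and that wave cuts off a bigon. Hence every closure is essential. The closure of a wave at $D_+$ is disjoint from the closure of any wave at $D_-$, so all closures have the same slope.

Choose one wave at each of $D_+$ and $D_-$. The complement in $T_b$ of these two waves and the two discs is a pair of annuli. Each remaining wave is an inessential arc in one of the annuli. Each arc which is not a wave spans one of them. Each circle is a core of one of them, because it is essential in $\boundary W$. This proves (1).

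Let $\hat{\gamma}$ consist of a core of each annulus, chosen to miss the waves and circles and to cross each spanning arc once. These cores separate $D_+$ from $D_-$. So $\gamma$ divides $\boundary W$ into two pairs of pants, and each curve of $\gamma$ is adjacent to both. An arc of $\zeta$ in one of the pairs of pants is either a wave or runs from $b$ to $\hat{\gamma}$. In both cases it is essential, so $\zeta$ meets $\gamma$ minimally.
\end{proof}

Call the slope in (1) the \defn{wave slope}. It is easy to identify when the curves bound discs.

\begin{lemma}\label{Lem: Wave Slope}
Let $H$ be a handlebody with boundary $\boundary W$. Suppose that $b$ and a curve $c$ bound discs $B$ and $E$ in $H$, and that $c$ meets $b$ minimally and non-trivially. Then $c$ has a wave, and the wave slope is the meridian of the solid torus $H - \inter{\eta}(B)$.
\end{lemma}

\begin{proof}
Remove the circles of $B \cap E$ by an isotopy. An arc of $B \cap E$ which is outermost in $E$ cuts off a disc in the solid torus. The boundary of that disc is the closure of a wave, and it is essential by Lemma \ref{Lem: Waves}.
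\end{proof}

Both lemmas hold equally with $a$ in place of $b$. We can now state the form of Taylor's inequality that we will use.

\begin{theorem}\label{Thm: Inequality}
Suppose that $L_\beta$ is the unknot and that $\boundary W$ is incompressible in $N$. Let $Q \subset N$ be a properly embedded surface without closed components, whose boundary curves are essential in $\boundary W$ and meet $b$ minimally. If $Q$ has no compressing disc and no $b$--boundary compressing disc, then
\[
-2\chi(Q) \geq \mc{M}_b(\boundary Q).
\]
\end{theorem}

\begin{proof}
No component of $Q$ is a disc, so $\chi(Q) \leq 0$ and we may assume that $\mc{M}_b(\boundary Q) > 0$. Choose $\gamma$ by applying Lemma \ref{Lem: Waves} to $\boundary Q$. The pairs of pants $R_\pm$ are incompressible and have norm one. A surface of norm zero with three boundary curves has a disc component, and no curve of $\gamma$ bounds a disc in $N$. Thus $(N,\gamma)$ is taut and Theorem \ref{Thm: Taylor} applies.

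Conclusion (1) fails by hypothesis, and (2) fails because $N[b]$ is a solid torus. An incompressible surface representing a non-zero class in a solid torus has a meridian disc as a component. So if (3) held, $N[b]$ would have a meridian disc disjoint from $\ob{\beta}$. That disc would compress $\boundary W$ in $N$. Hence (4) holds, and
\[
-2\chi(Q) \geq |\boundary Q \cap b| - |\boundary Q \cap \hat{\gamma}| = \mc{M}_b(\boundary Q). \qedhere
\]
\end{proof}

\section{Constructing $Q$}\label{Constructing Q}
Let $H$ be a 3--manifold having $\boundary W$ as a boundary component, and let $Y = N \cup H$. In the applications $Y$ is either the exterior of $L_\alpha$ or the result of a surgery on $L_\alpha$. Let $\mc{F}$ be one of the following families of surfaces:
\begin{itemize}
\item[(I)] all essential spheres in $Y$, where $Y$ is reducible;
\item[(II)] all tori isotopic to a given essential torus in $Y$, where $Y$ is irreducible.
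\end{itemize}
Call $F \in \mc{F}$ \defn{tight} if it is transverse to $\boundary W$ and to $b$ and, among such members of $\mc{F}$, it minimizes $(|F \cap b|, |F \cap \boundary W|)$ in lexicographic order. In contrast to \cite[Section 5]{T1}, we do not try to control the topological type of $F \cap H$. As a result, $F$ never has to leave the family $\mc{F}$.

\begin{lemma}\label{Lem: Tight}
Suppose that $F$ is tight and let $Q = F \cap N$.
\begin{enumerate}
\item Each curve of $F \cap \boundary W$ is essential in $\boundary W$.
\item $Q$ has no compressing disc in $N$, and $F \cap H$ has none in $H$.
\item $\boundary Q$ meets $b$ minimally, and $Q$ has no $b$--boundary compressing disc.
\item No annulus component of $Q$ is parallel into $\boundary W$ in $N$, and no annulus component of $F \cap H$ is parallel into $\boundary W$ in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D \subset Y$ be a disc with $D \cap F = \boundary D$. Then $\boundary D$ bounds a disc $D' \subset F$ such that $F' = (F - D') \cup D$ belongs to $\mc{F}$. In case (I) this is because one of the two spheres obtained by surgery along $D$ is essential. In case (II) it is because $F$ is incompressible and $Y$ is irreducible.

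If (1) fails, let $D \subset \boundary W$ be bounded by an innermost inessential curve, and push $F'$ off $\boundary W$ near $D$. If (2) fails, let $D$ be the compressing disc, and note that $D'$ must meet $\boundary W$. Either way $F' \cap \boundary W$ is a proper subcollection of $F \cap \boundary W$, contrary to tightness.

An isotopy of $F$ across an innermost bigon between $\boundary Q$ and $b$, or across a $b$--boundary compressing disc, removes two points of $F \cap b$. This proves (3). Finally, if (4) fails, push the region of parallelism through $\boundary W$, together with any part of $F$ that it contains. This deletes at least two curves of $F \cap \boundary W$ and creates none.
\end{proof}

\begin{corollary}\label{Cor: Accounting}
Suppose that $L_\beta$ is the unknot and that $\boundary W$ is incompressible in $N$. If $F$ is tight and meets $\boundary W$, then
\[
-2\chi(F) \geq \sum_P \big(\mc{M}_b(\boundary P) - 2\chi(P)\big),
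\]
where the sum is over the components $P$ of $F \cap H$.
\end{corollary}

\begin{proof}
By Lemma \ref{Lem: Tight}, Theorem \ref{Thm: Inequality} applies to $Q$. Now use $\chi(F) = \chi(Q) + \sum \chi(P)$ and $\boundary Q = \bigcup \boundary P$.
\end{proof}

Only a disc can contribute a negative term to this sum. The next section counts the waves on the boundaries of discs.

\section{Counting Waves}\label{Counting}

\begin{definition}
The discs $\alpha$ and $\beta$ form a \defn{homotopic pair} if $L_\alpha$ and $L_\beta$ are homotopic in $W$ but not isotopic in $W$.
\end{definition}

In this section $\alpha$ and $\beta$ form a homotopic pair, and the embedding of $W$ in $S^3$ plays no role. Write $K = L_\alpha$ and $C = W - \inter{\eta}(K)$. Then $C$ is a compression body. Cutting it along an essential disc $\delta$ produces a collar of $\boundary \eta(K)$, together with a solid torus if $\delta$ separates.

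Let $\widetilde{W}$ be the infinite cyclic cover of $W$ dual to $\beta$. It is a chain of solid tori $V_i$, for $i \in \Z$, each a copy of $W$ cut along $\beta$. Let $L_i$ be the core of $V_i$. A homotopy from $L_\beta$ to $K$ lifts to a homotopy from $L_i$ to a closed lift of $K$. Consequently, if $P \subset W$ is a properly embedded surface disjoint from $K$ and $\widetilde{P}$ is a component of its preimage, then
\begin{equation}\label{Eq: Cover}
\widetilde{P} \cdot L_i = 0 \quad \text{for every } i \in \Z.
\end{equation}
These equations survive any proper isotopy of $P$ in $W$, including one which crosses $K$.

The proof of the next proposition looks at the highest and lowest levels of a lift, a device which goes back to Magnus's proof of the Freiheitssatz.

\begin{proposition}\label{Prop: Four Waves}
If $\delta \subset W$ is an essential disc disjoint from $K$, and $\boundary \delta$ meets $b$ minimally, then $\mc{M}_b(\boundary \delta) \geq 4$.
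\end{proposition}

\begin{proof}
We first show that $\boundary \delta$ meets $b$. Suppose not, so that $\beta$ can be isotoped off $\delta$. If $\delta$ separates, then $\beta$ is a meridian disc of one of the two solid tori into which $\delta$ cuts $W$. In that case replace $\delta$ with a meridian disc of the solid torus not containing $K$, chosen to miss $\beta$. So we may assume that $\delta$ is non-separating. Then $K$ is a core of $W - \inter{\eta}(\delta)$. Since $K$ is not isotopic to $L_\beta$, the discs $\delta$ and $\beta$ are not parallel. Together they therefore cut $W$ into a ball, and $L_\beta \cdot \delta = \pm 1$. But $K \cdot \delta = 0$ and $K$ is homotopic to $L_\beta$, a contradiction.

Now isotope $\delta$ in $W$, fixing its boundary, so that $\delta \cap \beta$ consists of arcs. Let $\widetilde{\delta}$ be a lift of $\delta$. Let $m$ and $n$ be the least and greatest values of $i$ for which $\widetilde{\delta}$ meets $V_i$. By the first paragraph, $m < n$.

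Each component of $\widetilde{\delta} \cap V_n$ is a disc. Its boundary alternates between arcs in the disc $V_{n-1} \cap V_n$ and lifts of waves of $\boundary \delta$. Suppose that there is only one such lift in all of $\widetilde{\delta} \cap V_n$. Then $\widetilde{\delta} \cap V_n$ is a single disc bounded by the closure of a wave. By Lemma \ref{Lem: Waves} it is a meridian disc of $V_n$. Thus $\widetilde{\delta} \cdot L_n = \pm 1$, contradicting \eqref{Eq: Cover}.

So $\boundary \widetilde{\delta}$ contains at least two lifts of waves in $V_n$, and likewise at least two in $V_m$. Since $\boundary \widetilde{\delta}$ projects homeomorphically to $\boundary \delta$, these give four distinct waves.
\end{proof}

Let $W(r)$ be the result of surgery on $K \subset W$ with slope $r$. Since $K$ is the core of $W - \inter{\eta}(\alpha)$, we may regard $r$ as a slope on $T_a$. The manifold $W(r)$ is a handlebody, and cutting it along $\alpha$ gives a solid torus with meridian $r$.

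\begin{proposition}\label{Prop: Two Waves}
Suppose that $r$ is not the meridian $\mu$ of $K$. If $c$ bounds an essential disc in $W(r)$ and meets $b$ minimally, then $\mc{M}_b(c) \geq 2$.
\end{proposition}

\begin{proof}
The kernel of $H_1(\boundary W) \to H_1(W(r))$ is generated by $a$ and a curve of slope $r$ in $\boundary W - a$. In $W$, each of these curves is homologous to a multiple of $K$. Since $K \cdot \beta = L_\beta \cdot \beta = 0$, it follows that $c \cdot b = 0$. By \eqref{Eq: Signs}, it suffices to show that $c$ meets $b$.

Suppose that it does not. Isotope $a$ to meet $\zeta = b \cup c$ minimally, and consider the waves of $\zeta$ with respect to $a$. Proposition \ref{Prop: Four Waves}, applied to $\alpha$, shows that $b$ meets $a$. By Lemma \ref{Lem: Wave Slope}, applied in $W$, the curve $b$ has a wave and the wave slope of $\zeta$ is $\mu$. If $c$ meets $a$, the same lemma applied in $W(r)$ shows that the wave slope is $r$, a contradiction. If $c$ misses $a$, then $c$ has slope $\mu$ by Lemma \ref{Lem: Waves}. It is then a non-zero multiple of the core of $W(r) - \inter{\eta}(\alpha)$, and so cannot bound a disc in $W(r)$.
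\end{proof}

\section{Spheres and Tori}\label{Boring}
We keep the notation $K = L_\alpha$ and $C = W - \inter{\eta}(K)$. The exterior of $K$ is $N \cup C$.

\subsection{Reducing Spheres}

\begin{theorem}\label{Thm: Spheres}
Suppose that $\alpha$ and $\beta$ form a homotopic pair, that $L_\beta$ is the unknot, and that $\boundary W$ is incompressible in $N$. Then every Dehn surgery on $K$ is irreducible.
\end{theorem}

\begin{proof}
Suppose that $N \cup W(r)$ is reducible, so that $r \neq \mu$. Let $F$ be a tight essential sphere. It meets $\boundary W$, since $N$ and $W(r)$ are irreducible. By Lemma \ref{Lem: Tight}, each disc component of $F \cap W(r)$ is essential. Proposition \ref{Prop: Two Waves} then shows that every term of the sum in Corollary \ref{Cor: Accounting} is non-negative. But $-2\chi(F) = -4$.
\end{proof}

\subsection{Companion Tori}

\begin{theorem}\label{Thm: Tori}
Suppose that $\alpha$ and $\beta$ form a homotopic pair, that $L_\beta$ is the unknot, and that $\boundary W$ is incompressible in $N$. Then every essential torus in the exterior of $K$ has winding number zero.
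\end{theorem}

\begin{proof}
Let $F$ be an essential torus, isotoped to be tight. It suffices to find a trivial knot which is homologous to $K$ in $S^3 - F$, since a trivial knot in a knotted solid torus has winding number zero. The compression body $C$ contains no essential torus. So if $F$ misses $\boundary W$, it lies in $N$, and $L_\beta$ is the knot we want. Assume from now on that $F$ meets $\boundary W$.

The left side of the inequality in Corollary \ref{Cor: Accounting} is zero. By Proposition \ref{Prop: Four Waves}, a disc component of $F \cap C$ would contribute at least two to the right side. Any other component $P$ contributes at least $\mc{M}_b(\boundary P)$. Hence $F \cap C$ contains no discs, and
\begin{equation}\label{Eq: No Waves}
\mc{M}_b(F \cap \boundary W) = 0.
\end{equation}
There are no discs in $F \cap N$ either. So the curves of $F \cap \boundary W$ are essential and mutually parallel in $F$, and they cut $F$ into annuli. In particular, they all have the same linking number with $K$, up to sign. Each of them has the same linking number with $L_\beta$ as with $K$, because the two knots are homotopic in the interior of $W$.

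Let $P$ be a component of $F \cap C$. By Lemma \ref{Lem: Tight}, it is incompressible in $C$ and not parallel into $\boundary W$. It is therefore disjoint from some essential disc $\delta \subset C$. Indeed, choose an essential disc meeting $P$ minimally. If the intersection is non-empty, an outermost arc gives a boundary compression of $P$. That compression turns $P$ into an essential disc, which can be pushed off $P$. Cut $C$ along $\delta$. Say that $P$ has \defn{type 1} if it lies in the collar of $\boundary \eta(K)$, and \defn{type 2} if it lies in a solid torus $Z$. Let $c$ be a component of $\boundary P$.

Suppose that $P$ has type 1. Then $c$ is homologous in $W$ to a multiple of $K$, so $c \cdot b = 0$. By \eqref{Eq: Signs} and \eqref{Eq: No Waves}, $c$ is disjoint from $b$. Isotope $\boundary \delta$ in the complement of $c$ to meet $b$ minimally. By Proposition \ref{Prop: Four Waves} and Lemma \ref{Lem: Wave Slope}, it has waves whose slope is the meridian of $L_\beta$. Lemma \ref{Lem: Waves}, applied to $c \cup \boundary \delta$, shows that $c$ has that slope too. Hence $\lk(c,K) = \lk(c,L_\beta) = \pm 1$.

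Suppose that $P$ has type 2. Since $P$ is incompressible, $c$ is a non-zero multiple of the core of $Z$. That core and $K$ form a basis of $H_1(W)$, and $K \cdot \beta = 0$, so $c \cdot b \neq 0$. The annulus $P$ cuts $Z$ into two solid tori. Let $Z_P$ be the one which is not adjacent to $\delta$. It is bounded by $P$ and an annulus in $\boundary W$, and it misses $K$. Since $P$ is not parallel into $\boundary W$, the curve $c$ runs $s \geq 2$ times around $Z_P$. Thus $\lk(c,K)$ is divisible by $s$, and is not $\pm 1$.

It follows that all components of $F \cap C$ have the same type.

\subsubsection*{Case 1: The annuli have type 1}
Let $A$ be a component of $F \cap N$. Its boundary misses $b$, so it is a properly embedded annulus in the solid torus $N[b]$. Its core has linking number $\pm 1$ with $L_\beta$ and so generates $H_1(N[b])$. Hence $A$ divides $N[b]$ into two regions, and is parallel into $\boundary N[b]$ through each of them. The 2--handle lies in only one of the regions. The other shows that $A$ is parallel into $\boundary W$ in $N$, contrary to Lemma \ref{Lem: Tight}.

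\subsubsection*{Case 2: The annuli have type 2}
We move $L_\beta$ off $F$. Each annulus $P$ is incompressible in $W$, since $c \cdot b \neq 0$. So we may isotope $\beta$ in $W$, fixing $b$, until it meets $F$ only in arcs. The two ends of such an arc are intersections of $\boundary P$ with $b$ having opposite signs. By \eqref{Eq: No Waves}, they lie on different components of $\boundary P$. Thus $\beta$ cuts each $P$ into rectangles, which are properly embedded discs in the solid torus $W - \inter{\eta}(\beta)$.

A component $\widetilde{P}$ of the preimage of $P$ in $\widetilde{W}$ is an infinite strip. Since $c$ always crosses $b$ in the same direction, $\widetilde{P}$ meets each $V_i$ in exactly one rectangle. By \eqref{Eq: Cover}, that rectangle is not a meridian disc. So $F$ meets $W - \inter{\eta}(\beta)$ in boundary-parallel discs, and some core $L$ of this solid torus misses them all. The knot $L$ is trivial, disjoint from $F$, and homologous to $K$ in $W$.

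It remains to see that the homology can be taken to avoid $F$. The solid tori $Z_P$ have disjoint frontiers and all miss $K$, so any two of them are nested or disjoint. Let $W'$ be the closure of the complement of their union in $W$. The interior of $W'$ contains $K$ and misses $F$. The core of $Z_P$ has non-zero intersection number with $\beta$, whereas $L \cdot \beta = 0$ and $L$ is non-zero in $H_1(W)$. So $L$ lies in no $Z_P$, and hence lies in $W'$.

We recover $W$ from $W'$ by attaching the maximal solid tori $Z_P$ along their annuli $P$. Each map $H_1(P) \to H_1(Z_P)$ is injective, so by the Mayer--Vietoris sequence $H_1(W') \to H_1(W)$ is injective. Therefore $L$ is homologous to $K$ in $W'$, as required.
\end{proof}

\section{Transient Number One}\label{Transient}

\subsection{Three Possibilities}

\begin{MainThm}
If $K \subset S^3$ has transient number one, then at least one of the following holds:
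\begin{enumerate}
\item $K$ has tunnel number one.
\item $K$ lies in a knotted solid torus $V$ whose boundary is an essential torus of winding number zero. For every orientation-preserving embedding $h\colon V \to S^3$ with unknotted image, $h(K)$ has tunnel number at most one.
\item Every essential torus in the exterior of $K$ has winding number zero, and every Dehn surgery on $K$ is irreducible.
\end{enumerate}
\end{MainThm}

\begin{proof}
The knot $K$ is non-trivial. Choose an arc $\tau$ so that $K$ is homotopic in $W = \eta(K \cup \tau)$ to a trivial knot $K'$. Let $\alpha$ be the disc dual to $\tau$, so that $K = L_\alpha$.

\subsubsection*{Case 1: $\boundary W$ is incompressible in $N$}
We find $\beta$ as in \cite{EMS}. The exterior of $K'$ is a solid torus, so $\boundary W$ compresses in it. The compressing disc is an essential disc in $W$ disjoint from $K'$. If it separates $W$, replace it with a meridian disc of the solid torus not containing $K'$. We obtain a non-separating disc $\beta$ with $K' \subset W - \inter{\eta}(\beta)$.

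The class of $K'$ in $H_1(W)$ is that of $K$, which is primitive. So $K'$ has winding number one in this solid torus. It follows that $L_\beta$ is trivial and is homotopic in $W$ to $K$. Since $K$ is non-trivial, $\alpha$ and $\beta$ form a homotopic pair. Theorems \ref{Thm: Spheres} and \ref{Thm: Tori} give (3).

\subsubsection*{Case 2: $\boundary W$ is compressible in $N$}
There is a separating compressing disc, since one can be made by banding together two copies of a non-separating one. It expresses $N$ as a boundary connected sum of manifolds $E_1$ and $E_2$, each bounded by a torus.

If $E_i$ is not a solid torus, its complement in $S^3$ is a knotted solid torus containing $W$. In this solid torus $K'$, and hence $K$, has winding number zero. So every loop in $E_i$ has linking number zero with $K$. This cannot be so for both $i$, because $H_1(N) = H_1(E_1) \oplus H_1(E_2)$ surjects onto $H_1(N[a])$. Thus we may assume that $E_2$ is a solid torus. If $E_1$ is one as well, then $N$ is a handlebody and (1) holds.

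Otherwise, shrink $E_1$ slightly into the interior of $N$ and let $V$ be the closure of its complement. Let $h$ be as in (2). The exterior of $h(W)$ is obtained from $N$ by replacing $E_1$ with a solid torus, so it is a handlebody. Hence $h(K)$ has tunnel number at most one. If $K$ lies in a ball in $V$, then $h(K)$ is equivalent to $K$ and (1) holds. If not, $\boundary V$ is incompressible in the exterior of $K$. It is not boundary-parallel, since the winding number is zero. So (2) holds.
\end{proof}

\subsection{Connected Sums, Surgeries, and Satellites}
We need one more fact, due to Kouno, Motegi, and Shibuya \cite{KMS}. Suppose that a knot $J$ lies in an unknotted solid torus and meets every meridian disc at least twice. Then there are only finitely many $n$ for which $n$ full meridional twists of the solid torus carry $J$ to a knot equivalent to $J$.

\begin{theorem}\label{Thm: Prime}
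Knots with transient number one are prime.
\end{theorem}

\begin{proof}
Suppose that $K$ is composite and that $\tr(K) = 1$. Conclusion (1) of the Main Theorem contradicts Norwood's theorem \cite{N}. Conclusion (3) fails because a swallow-follow torus is essential and has winding number one. So (2) holds.

Let $\Sigma$ be a sphere decomposing $K$ into two non-trivial summands, transverse to $\boundary V$. Every curve on $\boundary V$ has linking number zero with $K$. Hence each curve of $\Sigma \cap \boundary V$ bounds a disc in $\Sigma - K$. Since $\boundary V$ is incompressible and the exterior of $K$ is irreducible, an innermost disc argument lets us isotope $\Sigma$ off $\boundary V$. One of the balls bounded by $\Sigma$ then lies in $V$.

Let $K_2$ be the summand in that ball, and let $K_1 \subset V$ be the result of replacing the knotted arc in the ball with an unknotted one. Then $K = K_1 \# K_2$, and $K_1$ has winding number zero in $V$. For each $h$ as in (2), the knot $h(K) = h(K_1) \# K_2$ has tunnel number at most one. By Norwood's theorem, $h(K_1)$ is trivial.

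Since $K_1$ is non-trivial, it cannot lie in a ball in $V$. As its winding number is zero, it meets every meridian disc of $V$ at least twice. But composing $h$ with any number of meridional twists gives another embedding as in (2), so every twist of $h(K_1)$ is trivial. This contradicts \cite{KMS}.
\end{proof}

\begin{example}
If $K_1$ and $K_2$ have unknotting number one, then $\tr(K_1 \# K_2) = 2$. This applies to the sum of the trefoil and the figure eight knot, whose double branched cover has cyclic first homology. It also applies to the sum of two untwisted Whitehead doubles of non-trivial knots, all of whose cyclic branched covers are homology spheres.
\end{example}

\begin{theorem}\label{Thm: Cabling}
Knots with transient number one satisfy the cabling conjecture. The trefoils are the only knots with unknotting number one which have a reducible surgery.
\end{theorem}

\begin{proof}
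Suppose that $\tr(K) = 1$ and that $K$ has a reducible surgery. Then (1) or (2) of the Main Theorem holds. In the first case $K$ is strongly invertible, and the conjecture holds for $K$ by \cite{EM}. In the second case $K$ is a satellite knot, and it holds by \cite{S3}.

Now suppose also that $K$ has unknotting number one. Scharlemann and Thompson \cite{ST} showed that a satellite knot with non-zero winding number does not have unknotting number one. So $K$ is not a cable of a non-trivial knot, and must be a $(p,q)$ torus knot. The unknotting number of that knot is $(|p|-1)(|q|-1)/2$ by \cite{KM}, so $K$ is a trefoil.
\end{proof}

\begin{corollary}\label{Cor: Satellites}
Let $K$ be a satellite knot whose exterior contains no essential torus of winding number zero. Then $K$ has transient number one if and only if it has tunnel number one. In particular, this holds for fibered satellite knots.
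\end{corollary}

\begin{proof}
The hypotheses exclude (2) and (3) of the Main Theorem, and the transient number never exceeds the tunnel number. An essential torus of winding number zero gives a subgroup $\Z^2$ of the commutator subgroup of the knot group. For a fibered knot, the commutator subgroup is free.
\end{proof}

Morimoto and Sakuma \cite{MS} classified the satellite knots with tunnel number one, and each has a torus knot as a companion. So, for example, every cable of a hyperbolic knot has transient number at least two.

\begin{remark}
It is natural to ask whether a sum of $n$ non-trivial knots has transient number at least $n$. Theorem \ref{Thm: Prime} is the case $n = 2$. Our argument gives nothing further for larger $n$, because Theorem \ref{Thm: Taylor} concerns a single 2--handle.
\end{remark}

\end{document}
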